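\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\theenumi}
\renewcommand{\theenumi}{(\roman{enumi})}

\newfont{\cyrr}{wncyr10}
\def\Sh{\mbox{\cyrr Sh}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\C{\mathbf{C}}
\def\O{\mathcal{O}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\m{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
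\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Frob}{Frob}

\title[Elliptic curves of stable rank one]
{Elliptic curves of stable rank one\\ in extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the Shafarevich-Tate conjecture, Mazur and Rubin showed that for
every cyclic extension $L/K$ of prime degree some elliptic curve over $K$ has
rank one over both fields. Assuming finiteness of Shafarevich-Tate groups, we
determine all finite extensions of number fields with this property: the only
obstruction comes from local root numbers. In particular, there are infinitely
many $E/K$ with $E(L)=E(K)\cong\Z$ as soon as one prime of $K$ has a single
prime of $L$ above it. For extensions of $\Q$ of any degree $d$ with Galois
group $S_d$, the finiteness assumption is not needed.
\end{abstract}

\maketitle

\section{Introduction and main results}

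For which finite extensions $L/K$ of number fields is there an elliptic curve
$E/K$ with $\rk E(L)=\rk E(K)=1$? The question comes from Poonen's work
\cite{poonen} on Hilbert's Tenth Problem. Mazur and Rubin
\cite[Theorem 1.13]{MR} found such a curve when $L/K$ is cyclic of prime
degree, assuming a weak form of the Shafarevich-Tate conjecture. They also
observed that root numbers should rule it out for certain biquadratic
extensions \cite[Remark 7.7]{MR}. We answer the question for every $L/K$.

By \emph{Conjecture $\Sh$} we mean the finiteness of the Shafarevich-Tate
group of every elliptic curve over every number field. A proof has recently
been announced (see its use in \cite{genus2}), but we carry it as a
hypothesis. We begin with two cases that are easy to state.

\begin{thm}\label{nonsplit}
Assume Conjecture $\Sh$. Suppose $L/K$ is a finite extension of number fields
and some prime of $K$ has only one prime of $L$ above it. Then there are
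elliptic curves $E/K$, with infinitely many $j$-invariants, such that
$E(L)=E(K)\cong\Z$.
\end{thm}

This covers cyclic extensions of every degree, all extensions of prime degree,
and all extensions defined by an Eisenstein polynomial.

\begin{thm}\label{generic}
Suppose $[L:K]\ge2$, and the Galois group of $L/K$, as a permutation group on
the $K$-embeddings of $L$, is doubly transitive and contains an odd
permutation. Then there are elliptic curves $E/K$, with infinitely many
$j$-invariants, such that $E(L)$ is torsion-free and the $2^\infty$-Selmer
groups of $E$ over $K$ and over $L$ both have corank one. If $K=\Q$, or if
$\Sh(E/K)[2^\infty]$ is finite, then $E(L)=E(K)\cong\Z$.
\end{thm}

The case $K=\Q$ of the last sentence uses the Selmer converse theorem of the
preprint \cite{converse}.

\subsection{The criterion}
Let $M$ be the Galois closure of $L/K$, let $G:=\Gal(M/K)$, and let $R$ be the
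set of finite primes of $K$ that ramify in $M$. The \emph{constituents} of
$L/K$ are the irreducible complex representations of $G$ that occur in the
permutation representation on the $K$-embeddings of $L$. A representation is
\emph{orthogonal} if it can be defined over the reals. For orthogonal $\rho$
and an elliptic curve $E_v/K_v$, write $w(E_v,\rho)=\pm1$ for the local root
number of the twist of $E_v$ by $\rho$.

\begin{defn}\label{unob}
The extension $L/K$ is \emph{unobstructed} if there are elliptic curves
$E_v/K_v$ for $v\in R$, a sign $s$, and $\gamma\in G$, such that for every
orthogonal constituent $\rho$ of $L/K$,
$$
s^{\dim\rho}\det\rho(\gamma)\prod_{v\in R}w(E_v,\rho)=
\begin{cases}-1&\text{if $\rho$ is trivial},\\ +1&\text{otherwise.}\end{cases}
$$
\end{defn}

\begin{thm}\label{main}
Assume Conjecture $\Sh$. For a finite extension $L/K$ of number fields, the
following are equivalent.
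\begin{enumerate}
\item There are elliptic curves $E/K$, with infinitely many $j$-invariants,
such that $E(L)=E(K)\cong\Z$.
\item There is an elliptic curve $E/K$ such that $\rk E(L)=\rk E(K)$ and this
rank is odd.
\item $L/K$ is unobstructed.
\end{enumerate}
\end{thm}

\begin{cor}\label{unram}
Assume Conjecture $\Sh$, and suppose no finite prime ramifies in $L/K$. Then
some elliptic curve over $K$ has rank one over both $K$ and $L$ if and only if
some $\gamma\in G$ has an even-dimensional fixed space in every nontrivial
orthogonal constituent of $L/K$.
\end{cor}

For example, an unramified quartic extension has such a curve if $G=S_4$, and
has none if $G=A_4$. When $L/K$ is obstructed one can still ask for a curve
with the same positive even rank over both fields. Our method does not produce
one, and we leave that question open.

\subsection{Controlling the Selmer group over a Galois extension}
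Put
$$
Z(E):=\varprojlim_m\Sel_{2^m}(E/M),\qquad X(E):=Z(E)\otimes\Q_2 .
$$
If $\Sh(E/M)$ is finite then $X(E)=E(M)\otimes\Q_2$. Write $E^\chi$ for the
twist of $E$ by $\chi:G_K\to\{\pm1\}$. A character is \emph{trivial at} a set
of places if it is trivial on their decomposition groups. Consider the
hypothesis
\begin{itemize}
\item[(H)] $E(M)[2]=0$, and $E$ has multiplicative reduction at a prime
$w\nmid2$ of $M$ with $\ord_w(\Delta_E)$ odd.
\end{itemize}
The following result is unconditional.

\begin{thm}\label{twist}
Suppose $E/K$ satisfies \textup{(H)} and $S$ is a finite set of places of $K$.
Then there is a $\chi:G_K\to\{\pm1\}$, trivial at $S$, such that
$(\wedge^2X(E^\chi))^G=0$.
\end{thm}

\subsection{Earlier work}
For quadratic $L/K$, Zywina \cite{zywina} constructed curves of rank one over
both fields unconditionally. His work followed the rank stability theorems for
quadratic extensions by which Koymans and Pagano \cite{KP} and Alp\"oge,
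Bhargava, Ho and Shnidman \cite{ABHS} settled Hilbert's Tenth Problem for
rings of integers. Smith \cite{smith} determined the distribution of
$2^\infty$-Selmer groups in many quadratic twist families. The main theorem
there excludes extra automorphisms, so it does not apply to the Weil
restriction of $E$ from $M$ to $K$ when $G\ne1$.

\subsection{Some remarks about the proofs}
In \cite{MR} the $2$-Selmer group is changed one prime at a time. When $|G|$
is even, distinct representations of $G$ become congruent modulo $2$, and we
work instead modulo a high power of $2$. We twist only at primes where the
local cohomology vanishes. The effect of twisting is then a polynomial
function of the set of primes used, and the Cebotarev theorem controls its
term of top degree.

The idea of comparing the twists at the vertices of a cube, and of governing
the top difference by a Frobenius element, is Smith's \cite{smith}. See also
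Morgan \cite{morgan} for the first-order variation. We remove the lower terms
by a Chevalley--Warning argument, as in Shafarevich's shrinking procedure
\cite[Chapter IX, \S6]{NSW}, and keep the top term by an estimate of Babai,
Nisan and Szegedy \cite{BNS}. Characters of order $4$ are used to recover a
factor of $2$ that is lost to symmetry.

Theorem \ref{twist} reduces Theorem \ref{main} to the parity of the
multiplicities in $E(M)\otimes\C$. We obtain these from theorems of
T.~and V.~Dokchitser, Mazur and Rubin, and Nekov\'a\v{r}, following the
strategy of \cite{DD11} of proving local identities by global arguments.

\subsection{Layout of the paper}
Section \ref{counting} contains two counting lemmas, and \S\ref{lifting}
lifts cohomology classes to group rings. Theorem \ref{twist} is proved in
\S\ref{lower}. We treat parity in \S\ref{parity} and prove the remaining
results in \S\ref{proofs}.

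\section{Two counting lemmas}\label{counting}

Both lemmas are well known.

\begin{lem}\label{CW}
Suppose $B$ is a finite abelian $2$-group, and $\Phi:\{0,1\}^N\to B$ is given
by a polynomial of degree at most $d$ with coefficients in $B$. If
$\Phi(0)=0$, then the zero set of $\Phi$ has density at least $2^{-d|B|}$.
\end{lem}

\begin{proof}
Write $B=\oplus_i\Z/2^{a_i}$ and lift the components of $\Phi$ to integer
polynomials $f_i$. The integer $\prod_i\binom{f_i-1}{2^{a_i}-1}$ is odd
exactly where $\Phi$ vanishes. On $\{0,1\}^N$ it is given by a multilinear
polynomial of degree at most $d|B|$, which has integer coefficients because it
has integer values. Finally, by induction on $N$, a nonzero multilinear
polynomial over $\F_2$ of degree at most $D$ is nonzero on a set of density at
least $2^{-D}$.
\end{proof}

For $h=(h_1,\dots,h_j)\in(\{0,1\}^N)^j$ put
$P(h):=\sum_{\nu=1}^N h_{1\nu}\cdots h_{j\nu}$.

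\begin{lem}[\cite{BNS}]\label{BNS}
Suppose $\Omega=\Omega_1\cap\dots\cap\Omega_j\subset(\{0,1\}^N)^j$, where
membership in $\Omega_i$ does not depend on $h_i$. If $P$ is even on $\Omega$,
then $\Omega$ has density at most $(1-2^{1-j})^{N/2^j}$.
\end{lem}

\begin{proof}
The density is the average of $(-1)^{P(h)}\prod_i1_{\Omega_i}(h)$. Apply the
Cauchy--Schwarz inequality $j$ times, at the $i$-th step doubling the variable
$h_i$ and discarding the factors $1_{\Omega_i}$. This bounds the $2^j$-th
power of the density by the average of $(-1)^{P(h+h')}$ over all $h,h'$, which
is $(1-2^{1-j})^N$.
\end{proof}

\section{Lifting cohomology classes}\label{lifting}

Fix for this section $E/K$ satisfying (H) and an integer $n\ge1$, and put
$\Lambda:=\Z/2^n$. Let $S$ be a finite set of places of $K$ containing $R$,
the places dividing $2\infty$, and the bad primes of $E$. Fix embeddings
$\bar K\hookrightarrow\bar K_v$, and so decomposition groups $G_v\subset G_K$.
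We write $G_{K,\Sigma}$ for the Galois group of the maximal extension of $K$
unramified outside $\Sigma$, and similarly for $M$. We use Poitou--Tate
duality as in \cite[Chapter VIII, \S6]{NSW}.

\begin{lem}\label{sigma}
There is a finite set $\Sigma\supset S$ such that the $\Sigma$-integers of $K$
have class number one and
$H^1(G_{M,\Sigma},E[2^n])\to\oplus_{w\mid\Sigma}H^1(M_w,E[2^n])$ is injective.
\end{lem}

\begin{proof}
The group $H^1(G_{M,S},E[2^n])$ is finite and contains the kernel for every
$\Sigma$. So it suffices to show that an everywhere locally trivial class
$z\in H^1(M,E[2^n])$ is zero. By the Cebotarev theorem, $z$ is inflated from
the image $\Pi$ of $G_M$ in $\mathrm{GL}_2(\Lambda)$ and is trivial on its
cyclic subgroups.

Inertia at the prime in (H) acts through all transvections along some vector
$e_1$. Since $E(M)[2]=0$, some conjugate $e_2$ of $e_1$ completes it to a
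basis. Hence $\Pi$ contains the elementary matrices $u_1,u_2$ fixing $e_1,e_2$,
and these generate $\SL_2(\Lambda)$. Choose a cocycle with $z(u_1)=0$. Since
$z(u_2)\in\Lambda e_2=(u_2-1)\Lambda e_1$, subtracting the coboundary of a
multiple of $e_1$ makes $z(u_2)=0$ as well. Thus $z$ is trivial on the normal
subgroup $\SL_2(\Lambda)$, which has no nonzero fixed vector, and $z=0$ by
inflation-restriction.
\end{proof}

Fix such a $\Sigma$.

\begin{defn}
A prime $\q\notin\Sigma$ of $K$ is \emph{silent} if it splits completely in
$M$ and its Frobenius has order $3$ on $E[2]$. A homomorphism
$\theta:G_K\to\Gamma$ to a finite abelian $2$-group is \emph{admissible} if it
is trivial at $\Sigma$ and ramified only at silent primes.
\end{defn}

Let $Y$ be a $\Z_2[G]$-lattice, and put
$$
W:=E[2^n]\otimes Y,\qquad H:=\oplus_{v\in\Sigma}H^1(K_v,W).
$$
If $\theta$ is admissible and $A$ is a finite $\Lambda[\Gamma]$-module, then
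$G_K$ acts on $A$ through $\theta$. Over $M$, or at a silent prime $\q$, all
composition factors of $W\otimes A$ are isomorphic to $E[2]$. Hence
$H^0(M,W\otimes A)=0$. By local duality and the Euler characteristic formula,
we also have $H^i(K_\q,W\otimes A)=0$ for all $i$. Therefore
$$
H^1_\Sigma(W\otimes A):=H^1(G_{K,\Sigma\cup Q},W\otimes A)
$$
is the same for every finite set $Q$ of silent primes containing those
ramified in $\theta$, and it is left exact in $A$. Write
$W[\Gamma]:=W\otimes\Lambda[\Gamma]$, and similarly for other modules. Since
$\theta$ is trivial at $\Sigma$, localization gives a map
$\loc:H^1_\Sigma(W[\Gamma])\to H[\Gamma]$.

\begin{lem}\label{lift}
Suppose $\theta:G_K\to\Gamma$ is admissible.
\begin{enumerate}
\item If $A$ is free over $\Lambda$, then localization at $\Sigma$ is
injective on $H^1_\Sigma(W\otimes A)$.
\item If $\Gamma\to\Gamma'$ is surjective, then so is
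$H^1_\Sigma(W[\Gamma])\to H^1_\Sigma(W[\Gamma'])$.
\end{enumerate}
\end{lem}

\begin{proof}
If $G_K$ acts trivially on $A$, then (i) follows from Lemma \ref{sigma},
because restriction to $M$ is injective. In general the kernel is a module
over the local ring $\Lambda[\Gamma]$. If it is nonzero, it contains some
$x\ne0$ killed by the maximal ideal $\m$. By left exactness,
$x\in H^1_\Sigma(W\otimes A[\m])$. Let $A_0$ be $A$ with the trivial Galois
action. The inclusion $A[\m]\subset A_0$ is equivariant, and it carries $x$ to
a nonzero class with the same localization. This contradicts the first case.

For (ii), let $J$ be the kernel of $\Lambda[\Gamma]\to\Lambda[\Gamma']$, a
free $\Lambda$-module. The obstruction to lifting a class lies in
$H^2(G_{K,\Sigma\cup Q},W\otimes J)$. It is trivial at $\Sigma$, where
$W[\Gamma]\to W[\Gamma']$ splits, and it is trivial at $Q$. The group of such
classes is dual to the locally trivial part of $H^1$ of the Cartier dual of
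$W\otimes J$. That vanishes by (i), applied to the duals of $Y$ and $J$.
\end{proof}

If $x\in H^1_\Sigma(W[\Gamma])$ lifts $x_0\in H^1_\Sigma(W)$, define its
\emph{defect} by
$$
\partial x:=\loc x-\loc x_0\in H[\Gamma].
$$
The defect commutes with pushing forward along homomorphisms
$\Gamma\to\Gamma'$.

For a finite set $\Sigma'\supset\Sigma$, let $K(\Sigma')$ be the field
generated over $K(\sqrt{-1})$ by the fourth roots of the $\Sigma'$-units of
$K$. Suppose $\q\notin\Sigma'$ splits completely in $K(\Sigma')$. Since the
$\Sigma'$-class number is one, class field theory gives a character
\begin{equation}\label{thetaq}
\theta_\q:G_K\to\Z/4
\end{equation}
that is trivial at $\Sigma'$, totally ramified at $\q$, and unramified
elsewhere. As $K(\Sigma')/K$ is a Galois $2$-extension, infinitely many such
$\q$ are silent.

\begin{lem}\label{invisible}
Suppose $c\in H^1_\Sigma(W)$ and $m\ge0$. There is an admissible
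$\theta':G_K\to\Gamma':=(\Z/4)^m$ such that each standard generator of
$\Gamma'$ is the image of an inertia element at a silent prime, and $c$ has a
lift $c'\in H^1_\Sigma(W[\Gamma'])$ with $\partial c'=0$.
\end{lem}

\begin{proof}
We use induction on $m$. Given $\theta'$ and $c'$, adjoin the characters
\eqref{thetaq} for $N$ new silent primes, and lift $c'$ to
$\Gamma'\times(\Z/4)^N$ by Lemma \ref{lift}. Let $\gamma_1,\dots,\gamma_N$ be
the new generators, and let $u$ generate $\Z/4$. For $h\in\{0,1\}^N$, push the
lift forward to $\Gamma'\times\Z/4$ by $\gamma_\nu\mapsto u^{h_\nu}$. This
sends $\gamma_\nu-1$ to $h_\nu(u-1)$, and $u-1$ is nilpotent. So the resulting
defect is a polynomial in $h$, whose degree is bounded and whose target is
fixed as $N$ grows. It vanishes at $h=0$. For large $N$, Lemma \ref{CW} gives
a zero $h\ne0$, and this $h$ completes the induction step.
\end{proof}

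\section{Twisting to lower the Selmer rank}\label{lower}

In this section we prove Theorem \ref{twist}. Add to $S$ the prime below the
one in (H), so that twists by characters trivial at $S$ satisfy (H). Replace
$E$ by such a twist with $\dim X(E)$ minimal, and then enlarge $S$ as in
\S\ref{lifting}. Writing $Z:=Z(E)$ and $Z_\chi:=Z(E^\chi)$, we have
\begin{equation}\label{minimal}
\rk Z_\chi\ge\rk Z\quad\text{for every $\chi$ trivial at $S$}.
\end{equation}
Since $E(M)[2]=0$, the $\Z_2$-module $Z$ is free and $Z/2^mZ$ injects into
$\Sel_{2^m}(E/M)$, and likewise for $Z_\chi$. Fix $e\ge0$ such that $2^e$
kills $\Sel_{2^m}(E/M)/(Z/2^mZ)$ for all $m$. Put
$$
g:=\ord_2|G|,\qquad j:=e+g+3,\qquad n:=j+g+2,
$$
and use the notation of \S\ref{lifting} with this $n$.

Suppose, for a contradiction, that $(\wedge^2X(E))^G\ne0$. Then
$Y:=\Hom(Z,\Z_2)$ carries a $G$-invariant alternating form that is nonzero
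modulo $2$. Its product with the Weil pairing is a \emph{symmetric} pairing
$$
\beta:T\times T\to\Z_2(1),\qquad T:=T_2E\otimes Y .
$$
With $W=T/2^nT$, the sum of the local Tate pairings for $\beta$ is an
antisymmetric pairing $\langle\ ,\ \rangle:H\times H\to\Lambda$. By
inflation-restriction, the identity map of $Z$ defines a class
$$
c\in(H^1(M,T_2E)\otimes Y)^G=H^1(K,T).
$$
We also write $c$ for its image in $H^1_\Sigma(W)$, and put $a:=\loc c\in H$.
Note two properties of $c$.
\begin{itemize}
\item[(a)] The cup product $c\cup c$ is locally trivial everywhere, because it
is killed by $2$ and $H^2(K_v,\Z_2(1))$ is torsion-free.
\item[(b)] The reduction $\bar c$ of $c$ modulo $2$ maps $G_{M(E[2])}$ onto
$T/2T=\Hom(Z/2Z,E[2])$. This is \cite[Lemma 3.5]{MR} for the subgroup
$Z/2Z\subset H^1(M,E[2])$, since (H) implies $\Gal(M(E[2])/M)\cong S_3$.
\end{itemize}

Let $N$ be a large integer. Apply Lemma \ref{invisible} with $m=(j-1)N$ to get
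$\theta'$, $\Gamma'$ and $c'$. Label the generators of $\Gamma'$ as
$\gamma_{i\nu}$, for $1\le i<j$ and $1\le\nu\le N$, and put
$t_{i\nu}:=\gamma_{i\nu}-1$. Let $I$ be the augmentation ideal of
$\F_2[\Gamma']$. On any group ring let $\iota$ be the involution induced by
inversion. For $\delta=\sum\delta_\gamma\gamma$ with $\delta_\gamma\in H$,
write $\langle\delta,a\rangle:=\sum\langle\delta_\gamma,a\rangle\gamma$.

\begin{prop}\label{signal}
For each $\nu$ there are an admissible $\theta_\nu:G_K\to\Z/4$ and an element
$\xi_\nu\in\F_2[\Gamma']$, with
$\xi_\nu\equiv t_{1\nu}\cdots t_{j-1,\nu}\pmod{I^j}$, such that every lift
$c''$ of $c'$ to $\Gamma'\times\Z/4$ satisfies
$$
\langle\partial c'',a\rangle\equiv t\,(\xi_\nu+\xi_\nu^\iota)\pmod{2,\,t^2}.
$$
Here $1+t$ is the generator of $\Z/4$.
\end{prop}

\begin{proof}
Let $\Sigma'$ consist of $\Sigma$ and the primes ramified in $\theta'$. On
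$U:=(T/2T)[\Gamma']$ define a $G_K$-invariant pairing
$$
B:U\times U\to\F_2[\Gamma'],\qquad B(x\gamma,y\gamma'):=\beta(x,y)\gamma\gamma'^{-1},
$$
where $G_K$ acts trivially on the target. Fix $\sigma_0\in G_M$ that generates
a pro-$3$ group and has order $3$ on $E[2]$. Represent $c'$ modulo $2$ by a
cocycle $b:G_{K,\Sigma'}\to U$ with $b(\sigma_0)=0$.

The class of $b\cup b$ is trivial at $\Sigma$, by (a) and $\partial c'=0$. It
is trivial at silent primes because the class of $b$ is. Since the
$\Sigma'$-class number is one, $b\cup b=d\phi$ for some cochain
$\phi:G_{K,\Sigma'}\to\F_2[\Gamma']$. Thus
\begin{equation}\label{phi}
\phi(\sigma\tau)=\phi(\sigma)+\phi(\tau)+B(b(\sigma),\sigma b(\tau)).
\end{equation}
In particular $\phi$ is a homomorphism on the subgroup where $b$ vanishes, so
$\phi(\sigma_0)=0$.

\medskip\noindent\emph{Step 1: the values of $b$.}
Let $F_0$ be the compositum of $M(E[2],\sqrt{-1})$ and the field cut out by
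$\theta'$. Then $U_0:=b(G_{F_0})$ is a $G_K$-submodule of $U$. Let $\eta$ be
an inertia element at a silent prime with $\theta'(\eta)=\gamma_{i\nu}$. It
acts on $U$ as $\gamma_{i\nu}$, so $U_0$ is an $\F_2[\Gamma']$-submodule. Also
$b(\eta)\in IU$, because $\bar c$ is unramified at that prime. For
$\sigma\in G_{M(E[2])}$, the commutator $[\eta,\sigma]$ lies in $G_{F_0}$, and
$$
b([\eta,\sigma])=(\eta-1)b(\sigma)-(\sigma-1)b(\eta)
\equiv t_{i\nu}\,\bar c(\sigma)\pmod{I^2U}.
$$
Choose $x,y\in T/2T$ with $\beta(x,y)\ne0$. By (b), there are
$\sigma,\tau\in G_{F_0}$ with
$$
b(\sigma)\equiv t_{1\nu}x\pmod{I^2U},\qquad
b(\tau)\equiv t_{2\nu}\cdots t_{j-1,\nu}\,y\pmod{I^{j-1}U}.
$$
Then $\xi_\nu:=B(b(\sigma),b(\tau))$ satisfies the stated congruence. By
\eqref{phi}, the element $\sigma_1:=\sigma_0[\sigma,\tau]$ has $b(\sigma_1)=0$
and $\phi(\sigma_1)=\xi_\nu+\xi_\nu^\iota$.

\medskip\noindent\emph{Step 2: the choice of $\theta_\nu$.}
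Take a finite Galois extension of $K$ that contains $F_0K(\Sigma')$ and
through which $b$ and $\phi$ factor. Let $\q\notin\Sigma'$ be unramified in
it, with Frobenius $\sigma_1$ at some place above $\q$. Then $\q$ is silent.
It splits completely in $K(\Sigma')$, since that field is a $2$-extension of
$K$ and is abelian over $K(\sqrt{-1})$. Let $\theta_\nu:=\theta_\q$ be as in
\eqref{thetaq}, and let $\psi:G_K\to\F_2$ be its reduction.

\medskip\noindent\emph{Step 3: reciprocity.}
Modulo $(2,t^2)$, the class $c''$ is represented by $b+t\epsilon$, where
$\epsilon$ is a cochain on $G_{K,\Sigma'\cup\{\q\}}$ with
$d\epsilon=\psi\cup b$. So $\epsilon\cup b+\psi\cup\phi$ is a $2$-cocycle, and
its local invariants at $\Sigma'\cup\{\q\}$ sum to zero. At $\Sigma'$ we have
$\psi=0$. Hence the silent primes in $\Sigma'$ contribute zero, and the places
in $\Sigma$ contribute the coefficient of $t$ in
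$\langle\partial c'',a\rangle$. On the decomposition group at the chosen place
above $\q$, the cocycle $b$ vanishes, $\psi$ is ramified, and $\phi$ is an
unramified homomorphism. The invariant there is
$\phi(\sigma_1)=\xi_\nu+\xi_\nu^\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
Let $\theta:=(\theta',\theta_1,\dots,\theta_N)$, with values in
$\Gamma:=\Gamma'\times(\Z/4)^N$, and call the new generators $\gamma_{j\nu}$.
Using Lemma \ref{lift}, fix a lift of $c'$ to $\Gamma$. Fix also a lift to
$\Gamma$ of every element $y$ of the finite group
$$
H^1_\Sigma(E[2^n]\otimes\Z_2[G])=H^1(G_{M,\Sigma},E[2^n]).
$$
The local group for the lattice $\Z_2[G]$ is
$H_M:=\oplus_{w\mid\Sigma}H^1(M_w,E[2^n])$.

Let $\Gamma_1:=\Z/4\times(\Z/2)^{j-1}$, with generators $u_1,\dots,u_j$, and
put $t_i:=u_i-1$. Each $h\in(\{0,1\}^N)^j$ defines a homomorphism
$\Gamma\to\Gamma_1$ by $\gamma_{i\nu}\mapsto u_i^{h_{i\nu}}$. Let
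$\partial_hc$ and $\partial_hy$ be the defects of the images of our lifts. Let
$\Omega_i$ be the set of $h$ such that all these defects vanish after $h_i$ is
replaced by $0$, and let $\Omega:=\cap_i\Omega_i$.

As in Lemma \ref{invisible}, $\Omega$ is the zero set of a polynomial map
whose degree is bounded and whose target is fixed as $N$ grows, and
$0\in\Omega$. By Lemmas \ref{CW} and \ref{BNS}, if $N$ is large we can fix
$h\in\Omega$ with $P(h)$ odd. Each defect at $h$ vanishes when any one $u_i$
is set equal to $1$, so
\begin{equation}\label{div}
\partial_hc\in t_1\cdots t_jH[\Gamma_1],\qquad
\partial_hy\in t_1\cdots t_jH_M[\Gamma_1].
\end{equation}
Let $\chi$ be the character of $\Gamma_1$ sending every $u_i$ to $-1$. We view
it also as a character of $G_K$, trivial at $\Sigma$. Put
$\delta:=\partial_hc$ and $D=\sum D_\gamma\gamma:=\langle\delta,a\rangle$. We
compute $\chi(D)\in\Lambda$ in two ways.

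\medskip\noindent\emph{Step 1: $\chi(D)\equiv2^{j+1}\pmod{2^{j+2}}$.}
Let $u:=u_1\cdots u_j$. By \eqref{div}, $D=t_2\cdots t_jD'$ with $D'$ in the
augmentation ideal of $\Lambda[\langle u_1\rangle]$. The coefficients of $u_1$
and $u_1^{-1}$ in $D'$ are $D_u$ and $D_{u^{-1}}$, so
$$
\chi(D)=(-2)^j(D_u+D_{u^{-1}}).
$$
Now $a+\delta$ is the localization of a global class. Pair this class with
itself, using the invariant pairing on $W[\Gamma_1]$ that sends
$(x\gamma,y\gamma')$ to $\beta(x,y)$ if $\gamma=u\gamma'$ and to $0$
otherwise. Reciprocity gives
$$
D_u-D_{u^{-1}}+\sum_\gamma\langle\delta_{u\gamma},\delta_\gamma\rangle=0 .
$$
The sum is divisible by $4$, because $\delta$ is divisible by $t_2t_3$ and
$t_2t_3(t_2t_3)^\iota=4t_2t_3$. Hence
$\chi(D)\equiv2^{j+1}D_u\pmod{2^{j+2}}$.

Let $\xi_{\nu,h}$ be the image of $\xi_\nu$ in $\F_2[\Gamma_1]$. Since
$\partial c'=0$ and $t_j^2\equiv0\pmod2$, Proposition \ref{signal} gives
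$$
D\equiv t_j\sum_\nu h_{j\nu}(\xi_{\nu,h}+\xi_{\nu,h}^\iota)\pmod 2 .
$$
The coefficient of $u_1\cdots u_{j-1}$ in $\xi_{\nu,h}+\xi_{\nu,h}^\iota$
equals its coefficient in the image of $\xi_{\nu,h}$ in $\F_2[(\Z/2)^{j-1}]$.
The ideal $I^j$ maps to zero in that ring, so the coefficient is
$h_{1\nu}\cdots h_{j-1,\nu}$. Therefore $D_u\equiv P(h)\equiv1\pmod2$.

\medskip\noindent\emph{Step 2: $\chi(D)\equiv0\pmod{2^{j+2}}$.}
For $v\in\Sigma$, our fixed embeddings identify $E^\chi$ with $E$ over $K_v$,
and hence over $M\otimes_KK_v$. Let $\cL\subset H_M$ be the image of
$H^1(G_{M,\Sigma},E[2^n])$. By Poitou--Tate duality it is its own orthogonal
complement. Applying $\chi$ to \eqref{div} shows that every element of $\cL$
is congruent modulo $2^jH_M$ to the localization of a class in
$H^1(M,E^\chi[2^n])$ that is unramified outside $\Sigma$ and the silent
primes. By reciprocity such localizations are orthogonal to $\loc Z_\chi$.
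Hence $2^{n-j}\loc Z_\chi\subset\cL$.

Elements of $\loc Z_\chi$ satisfy the Kummer conditions, so in fact
$2^{n-j}\loc Z_\chi$ is contained in $\loc\Sel_{2^n}(E/M)$. With
$k:=n-j+e=j-1$, we get
$$
2^k\loc Z_\chi\subset\loc Z .
$$
By Lemma \ref{lift}(i), $\loc Z$ and $\loc Z_\chi$ are free $\Lambda$-modules
of ranks $\rk Z$ and $\rk Z_\chi$. So \eqref{minimal} forces
$2^k\loc Z_\chi=2^k\loc Z$. Consequently there is a $c_0\in Z_\chi\otimes Y$
with
$$
2^j(\loc c_0-\res a)=0\quad\text{in }H_M\otimes Y,
$$
where $\res$ denotes restriction to $M$.

The element $a+\chi(\delta)$ is the localization of a class in
$H^1_\Sigma(W\otimes\chi)$. Restrict that class to $M$ and pair it with $c_0$.
The Kummer conditions are isotropic, so $\res a$ is orthogonal to $\loc c_0$.
Since $\chi(\delta)\in2^jH$, reciprocity over $M$ gives
$$
0=\langle\res\chi(\delta),\loc c_0\rangle
=\langle\res\chi(\delta),\res a\rangle=|G|\,\chi(D).
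$$
As $n=j+g+2$, this proves Step 2.

The two steps contradict each other, so $(\wedge^2X(E))^G=0$.
\end{proof}

\section{Parity of multiplicities}\label{parity}

We assume Conjecture $\Sh$ throughout this section. For an elliptic curve
$E/K$ and an orthogonal Artin representation $\rho$ of $G_K$, let
$m(E,\rho):=\dim(E(\bar K)\otimes\rho)^{G_K}$, and let $w(E,\rho)$ be the
global root number.

\begin{prop}\label{parityprop}
We have $(-1)^{m(E,\rho)}=w(E,\rho)$.
\end{prop}

Put $\Delta(\rho):=(-1)^{m(E,\rho)}w(E,\rho)$. This sign is multiplicative in
direct sums, invariant under induction, and trivial on representations of the
form $\sigma\oplus\bar\sigma$. We quote two theorems.

\begin{thm}[T.~and V.~Dokchitser]\label{DD}
We have $\Delta(\rho)=1$ if $\rho$ is a character of order at most $2$, or a
two-dimensional irreducible representation of a dihedral Galois group of order
twice a prime power.
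\end{thm}

The first case is the parity conjecture, deduced from Conjecture $\Sh$ in
\cite{DD11}. The second follows from it and the $p$-parity theorem for
$\rho\oplus1\oplus\det\rho$. That theorem is proved in \cite[\S4]{DD09} under
a restriction at $2$ and $3$, which is removed in \cite{DD11}.

\begin{thm}[Mazur and Rubin \cite{MR07}, Nekov\'a\v{r} \cite{nekovar}]\label{Nek}
Suppose $p$ is odd and $\O$ is the ring of integers of a finite extension of
$\Q_p$. For $i=1,2$ let $T_i$ be an $\O$-lattice in a geometric representation
$V_i$ of $G_K$ with $H^0(K,V_i)=0$. Suppose the $T_i$ have perfect alternating
pairings to $\O(1)$, and their reductions are identified with one symplectic
module $\bar T$. Let $\cF_{i,v}\subset H^1(K_v,\bar T)$ be the image of
$H^1_f(K_v,T_i)$, and put
$\delta_v:=\dim\cF_{1,v}/(\cF_{1,v}\cap\cF_{2,v})$. Then
$$
\dim H^1_f(K,V_1)-\dim H^1_f(K,V_2)\equiv\sum_{v\nmid\infty}\delta_v\pmod2,
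$$
and for $v\nmid p\infty$ the ratio of the local root numbers of $V_1$ and
$V_2$ is $(-1)^{\delta_v}$.
\end{thm}

By Serre's induction theorem \cite{serre}, an orthogonal representation is an
integer combination of representations induced from characters of order at
most $2$, from sums $\sigma\oplus\bar\sigma$, and from dihedral
representations. So it suffices to prove Proposition \ref{parityprop} for
dihedral $\rho$, over every base field.

Fix a quadratic extension $K'/K$. Call an idele class character $\psi$ of $K'$
of finite order \emph{anticyclotomic} if it is trivial on the ideles of $K$,
and put $\Delta(\psi):=\Delta(\Ind\psi)$. We must show that $\Delta(\psi)=1$.
Write $\psi_v$ for the component of $\psi$ on $(K'\otimes K_v)^\times$. For
any prime $\ell$, there is an anticyclotomic character of $\ell$-power order
with prescribed components of $\ell$-power order at finitely many places.
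Indeed, we may take $\psi(x)=\eta(x/\bar x)$, with $\eta$ given by the
Grunwald--Wang theorem.

\begin{lem}\label{odd}
Suppose $p$ is an odd prime, and $\psi_1,\psi_2$ are anticyclotomic with
$\psi_1/\psi_2$ of $p$-power order. Then
$\Delta(\psi_1)\Delta(\psi_2)=\prod_{v\mid p}\kappa_v$, where the sign
$\kappa_v$ depends on $\psi_1,\psi_2$ only through $\psi_{1,v},\psi_{2,v}$. We
have $\kappa_v=1$ if $\psi_{1,v}=\psi_{2,v}$ or if $v$ splits in $K'$.
\end{lem}

\begin{proof}
Apply Theorem \ref{Nek} to $T_i=T_pE\otimes\Ind\psi_i$, and let $\kappa_v$ be
$(-1)^{\delta_v}$ times the ratio of the local root numbers. Only the split
case needs comment. There $T_i$ is locally the sum of $T_pE\otimes\psi_i$ and
its dual, and both root numbers are $1$. Accordingly
$\cF_{i,v}=C_i\oplus C_i^\perp$. Both $C_i$ have dimension $[K_v:\Q_p]$ plus
that of the residual $H^0$, so $\delta_v=2\dim C_1/(C_1\cap C_2)$.
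\end{proof}

\begin{lem}\label{two}
Suppose $\mu$ and $\xi$ are anticyclotomic, $\mu$ of odd order and $\xi$ of
$2$-power order. Suppose every place $v$ of $K$ with $\xi_v\ne1$ is prime to
$2\infty$, is unramified in $K'$, and satisfies one of the following:
\begin{enumerate}
\item $E$ has good reduction at $v$, and $\mu$ and $\xi$ are unramified at $v$;
\item the order of $\mu$ on inertia at $v$ is divisible by a prime $\ell\ge5$.
\end{enumerate}
Then $\Delta(\mu\xi)=\Delta(\mu)$.
\end{lem}

\begin{proof}
Let $\O$ be a cyclotomic ring of integers containing the values of $\mu$ and
$\xi$, and let $\p$ be a prime of $\O$ above $2$. For $\psi\in\{\mu,\mu\xi\}$,
the $\O$-lattice $\Ind\psi$ has a perfect invariant symmetric $\O$-bilinear
form $b$. Let $A_\psi:=E\otimes_\Z\Ind\psi$. This abelian variety over $K$ is
a twist of a power of $E$, its Shafarevich-Tate group is finite, and
$A_\psi(K)$ has $\O$-rank $m(E,\Ind\psi)$.

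Every invariant symmetric $\Z$-bilinear form on $\Ind\psi$ defines a
homomorphism $A_\psi\to A_\psi^\vee$ that comes from a line bundle over $K$.
Indeed, a linear form $f$ on $\Ind\psi$ gives a map $A_\psi\to E$ over
$\bar K$. By the theorem of the cube the pullback of the divisor class of the
origin is quadratic in $f$, so it extends to a Galois-equivariant additive map
from symmetric forms to $\mathrm{Pic}(A_{\psi,\bar K})$.

Apply this to the forms $\mathrm{Tr}(\alpha b/\mathfrak d)$, where
$\alpha\in\O$ and $\mathfrak d$ generates the different. For $\alpha=1$ we get
an isomorphism $A_\psi\cong A_\psi^\vee$ for which $\O$ is self-adjoint. By
Tate's theorem (see \cite{PS}), the resulting perfect pairing on
$\Sh(A_\psi/K)$ satisfies $\langle x,\alpha x\rangle=0$ for all $\alpha$. So
it comes from a perfect alternating $\O$-bilinear pairing, and
$\Sh(A_\psi/K)[\p]$ has even dimension over $\O/\p$. Hence
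$$
m(E,\Ind\psi)\equiv\dim\Sel_\p(A_\psi/K)-\dim A_\psi(K)[\p]\pmod 2 .
$$

Since $\xi\equiv1\pmod\p$, we have $A_\mu[\p]=A_{\mu\xi}[\p]$. We claim that
the local conditions for the two Selmer groups agree at every $v$, and that so
do the local root numbers. This is clear if $\xi_v=1$. In case (i) both
conditions are the unramified one, and both root numbers are $1$.

In case (ii), inertia has no nonzero invariants on $A_\psi[\p]$, so the local
$H^1$ vanishes. If $v$ splits in $K'$, both root numbers are $1$. If $v$ is
inert, the root number is $(-1)^{f(\psi)}$ times a sign independent of $\psi$,
where $f(\psi)$ is the conductor exponent of the twist of $E/K'_v$ by $\psi$.
This is the formula for conjugate-symplectic representations over an
unramified quadratic extension \cite[\S3]{GGP}. The eigenvalues of inertia on
the Tate module have order dividing $12$, so neither twist has inertia
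invariants. Since $\xi$ is tame at $v$, we get $f(\mu\xi)=f(\mu)$. This proves
the claim and the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{parityprop}]
It suffices to show that $\kappa_v=1$ in Lemma \ref{odd} when $\psi_2$ is the
prime-to-$p$ part of $\psi_1$. For then we can remove the odd primary parts of
$\psi$ one at a time, and finish with Theorem \ref{DD}.

Fix $v\mid p$, not split in $K'$, and put $\lambda:=\psi_{1,v}$. For each
prime $\ell$ dividing $2p$ or the order of $\lambda$, choose an anticyclotomic
$\chi_\ell$ of $\ell$-power order whose component at $v$ is the $\ell$-part of
$\lambda$. For odd $\ell$, take it to be trivial at all places above $\ell$
other than $v$. Let $\chi'$ be the product of the $\chi_\ell$ with
$\ell\ne2,p$. Use Lemma \ref{odd} at $p$, then at the other odd primes, and
then Theorem \ref{DD}. This gives
$$
\kappa_v=\Delta(\chi_p\chi_2\chi')\Delta(\chi_2\chi')
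=\Delta(\chi_p\chi_2)\Delta(\chi_2)=\Delta(\chi_p\chi_2).
$$
We are still free to choose $\chi_2$ conveniently.

\medskip\noindent\emph{Case 1: $v$ ramifies in $K'$.}
The $2$-part of $\lambda$ is unramified of order at most $2$. So we can take
$\chi_2$ to be the restriction of a character $\eta:G_K\to\{\pm1\}$. Then
$\Ind(\chi_p\chi_2)=\eta\otimes\Ind\chi_p$, and Theorem \ref{DD} for $E^\eta$
gives $\kappa_v=1$.

\medskip\noindent\emph{Case 2: $v$ is inert in $K'$.}
Take $\chi_2$ to be trivial at every place other than $v$ that divides
$2\infty$, is bad for $E$, or ramifies in $K'$ or $\chi_p$. Let $Q$ consist of
$v$ and the primes where $\chi_2$ ramifies.

Base change to a cyclic quintic extension of $K$ does not alter $\Delta$,
because its nontrivial characters come in conjugate pairs. Make such a base
change, with the primes of $Q$ inert. Each $w\in Q$ now has a residue field of
order $q^5$ with $q$ odd. The tame inertia quotient of
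$(K'\otimes K_w)^\times/K_w^\times$ is cyclic of order $q^5\pm1$. This order
has a prime factor $\ell_w\ge5$, since $(q^5\pm1)/(q\pm1)$ exceeds $1$ and is
prime to $6$. Note that $w\nmid\ell_w$.

Choose an anticyclotomic $\nu_w$ of $\ell_w$-power order that is ramified at
$w$, and trivial at the rest of $Q$ and above $\ell_w$. Then
$\mu:=\chi_p\prod_w\nu_w$ and $\xi:=\chi_2$ satisfy the hypotheses of Lemma
\ref{two}. By Lemma \ref{odd}, multiplication by $\nu_w$ does not alter
$\Delta$. Hence
$$
\Delta(\chi_p\chi_2)=\Delta(\mu\chi_2)=\Delta(\mu)=\Delta(\chi_p)=1,
$$
the last equality by Theorem \ref{DD}.
\end{proof}

\section{Proofs of Theorems \ref{nonsplit}, \ref{generic} and \ref{main}}
\label{proofs}

Call a function on the orthogonal representations of $G$ \emph{elementary} if
it has the form $\rho\mapsto s^{\dim\rho}\det\rho(\gamma)$, with $s=\pm1$ and
$\gamma\in G$. The elementary functions form a group. Considering the
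eigenvalues of $\gamma$ gives
\begin{equation}\label{fixed}
(-1)^{\dim\rho}\det\rho(\gamma)=(-1)^{\dim\rho^\gamma}.
\end{equation}
We use the following formulas for local root numbers \cite{rohrlich}, where
$f_v$ is the conductor exponent of $E_v$:
\begin{equation}\label{roots}
w(E_v,\rho)=\begin{cases}
(-1)^{\dim\rho}&\text{if $v\mid\infty$},\\
w(E_v)^{\dim\rho}\det\rho(\Frob_v)^{f_v}&\text{if $v\nmid\infty$ and $v\notin R$},\\
(\det\rho)_v(-1)&\text{if $E_v$ has good reduction},\\
(\det\rho)_v(-1)\cdot(-1)^{\dim\rho^{G_v}}&\text{if $E_v$ is split multiplicative}.
\end{cases}
\end{equation}
The first three are elementary. So for every $E/K$ there is an elementary $u$
with
\begin{equation}\label{global}
w(E,\rho)=u(\rho)\prod_{v\in R}w(E/K_v,\rho).
\end{equation}

\begin{lem}\label{start}
Suppose elliptic curves $E_v/K_v$ are given for $v\in R$. There are elliptic
curves $E/K$, with infinitely many $j$-invariants, with the following
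property. For every elementary $u$, some quadratic twist $E'$ of $E$ satisfies
\textup{(H)}, has $E'(M)$ torsion-free, and has
$$
w(E',\rho)=u(\rho)\prod_{v\in R}w(E_v,\rho)\quad\text{for all orthogonal $\rho$}.
$$
Moreover, there is a finite set $S$ such that these three properties hold for
every twist of $E'$ by a quadratic character trivial at $S$.
\end{lem}

\begin{proof}
Choose primes of $K$ outside $R$ with distinct residue characteristics at
least $5$: primes $v_0,\dots,v_4$ that split completely in $M$, and for each
$\gamma\ne1$ in $G$ a prime $v_\gamma$ with Frobenius $\gamma$. By weak
approximation we can choose $E$, with infinitely many $j$-invariants, having
\begin{itemize}
\item the same local root numbers as $E_v$ for $v\in R$, which is an open
condition on the coefficients by \cite{kisin};
\item nonsplit multiplicative reduction with $\ord(\Delta_E)=1$ at $v_0$,
$v_1$ and all $v_\gamma$;
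\item good reduction at $v_2$, with $E(K_{v_2})[2]=0$;
\item reduction of type $\mathrm{I}_0^*$ at $v_3$ and $v_4$.
\end{itemize}
The conditions at $v_1$ and $v_2$ give (H). Those at $v_3$ and $v_4$ exclude
torsion of odd order in $E(M)$.

Let $S_0$ contain these primes, $R$, the places dividing $2\infty$, and the
bad primes of $E$. Given $s$ and $\gamma$, choose a quadratic $\chi$ that is
unramified at $v_0$ with $\chi(\Frob_{v_0})=s$, ramified at $v_\gamma$ if
$\gamma\ne1$, and trivial at the rest of $S_0$. Twisting by $\chi$ multiplies
the local root number at $v_0$ by $s^{\dim\rho}$. At $v_\gamma$ it replaces
$\det\rho(\gamma)$ by $\chi_v(-1)^{\dim\rho}$, and at $v\notin S_0$ it
replaces $1$ by $\chi_v(-1)^{\dim\rho}$. By the product formula,
$$
w(E^\chi,\rho)=s^{\dim\rho}\det\rho(\gamma)\,w(E,\rho).
$$
With \eqref{global}, this gives $E'$. The same computation proves the last
assertion, if $S$ contains $S_0$ and the bad primes of $E'$.
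\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Frobenius reciprocity, $\rk E(L)=\rk E(K)$ if and only if $m(E,\rho)=0$ for
every nontrivial constituent $\rho$ of $L/K$. Clearly (i) implies (ii), and
(ii) implies (iii) by Proposition \ref{parityprop} and \eqref{global}.

Suppose (iii) holds. Apply Lemma \ref{start} to the data in Definition
\ref{unob}, and then apply Theorem \ref{twist} to $E'$ and $S$. We obtain
curves $E$, with infinitely many $j$-invariants, such that $E(M)$ is
torsion-free, the root numbers $w(E,\rho)$ are the signs in Definition
\ref{unob}, and $\wedge^2(E(M)\otimes\C)$ has no nonzero $G$-invariants.

The representation $E(M)\otimes\C$ is self-dual. A symplectic summand, a pair
of dual summands, or a repeated orthogonal summand would give an invariant in
its exterior square. So for irreducible $\rho$ we have $m(E,\rho)\le1$, and
$m(E,\rho)=0$ unless $\rho$ is orthogonal. Proposition \ref{parityprop} now
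shows that $\rk E(K)=1$, and that $m(E,\rho)=0$ for the other constituents of
$L/K$. Thus every $x\in E(L)$ has a nonzero multiple in $E(K)$. For
$\gamma\in G$ the point $\gamma x-x$ is then torsion, hence zero. So
$E(L)=E(K)\cong\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unram}]
Here $R$ is empty, so $s=-1$ in Definition \ref{unob}. Apply \eqref{fixed} and
Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsplit}]
Let $v$ be the given prime. Then $G_v$ is transitive on the $K$-embeddings of
$L$, so $\rho^{G_v}=0$ for every nontrivial constituent $\rho$. If $v\in R$,
take $E_v$ split multiplicative. At the other primes of $R$ take curves with
good reduction. By \eqref{roots}, and by \eqref{fixed} with $\gamma=\Frob_v$
if $v\notin R$, the product of their root numbers is $(-1)^{\dim\rho^{G_v}}$
times an elementary function. So $L/K$ is unobstructed, and Theorem \ref{main}
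applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
We do not assume Conjecture $\Sh$ here. Write $r(E/F)$ for the
$2^\infty$-Selmer corank. The $2$-parity conjecture is known for an elliptic
curve over every quadratic extension of its field of definition \cite{DD11}.
Hence, for $F=K$ and $F=L$, the sign $(-1)^{r(E/F)}w(E/F)$ is unchanged by
quadratic twisting.

Take $E$ as in Lemma \ref{start}, for any choice of the $E_v$. On the trivial
representation and on the permutation representation of $L/K$, an elementary
function takes the values $s$ and $s^{[L:K]}\mathrm{sgn}(\gamma)$. All four
pairs of signs occur, because $G$ contains an odd permutation. So we can
choose $u$ such that $r(E'/K)$ and $r(E'/L)$ are both odd. They remain odd for
the twist $E''$ of $E'$ given by Theorem \ref{twist}, with $S$ as in Lemma
\ref{start}.

By double transitivity the permutation representation is $1\oplus\rho$, with
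$\rho$ absolutely irreducible, rational and orthogonal. The multiplicities
$m_1$ and $m_\rho$ of its summands in $X(E'')$ are therefore at most one.
Since $r(E''/K)=m_1$ and $r(E''/L)=m_1+m_\rho$ are odd, both coranks are one.

When $K=\Q$, Selmer corank one implies that $\Sh(E''/\Q)$ is finite
\cite{converse}. Whenever $\Sh(E''/K)[2^\infty]$ is finite, we have
$1=\rk E''(K)\le\rk E''(L)\le1$. Since $E''(M)$ is torsion-free, it follows as
before that $E''(L)=E''(K)\cong\Z$.
\end{proof}

\end{document}
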